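\documentclass[10pt]{article}

\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\nn}{\mathbb{N}}
\newcommand{\Ra}{\Rightarrow}
\newcommand{\step}[1]{\xrightarrow{#1}}
\newcommand{\wstep}[1]{\overset{#1}{\Longrightarrow}}
\newcommand{\Fw}{\mathbf{F}_{\omega}}
\newcommand{\Br}{\textsc{Branching}}
\newcommand{\Wk}{\textsc{Weak}}
\newcommand{\Reach}{\mathit{Reach}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}


\begin{document}

\title{Branching Bisimilarity of Basic Parallel Processes\\ is Ackermann-Complete}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the complexity of branching bisimilarity on basic parallel processes (BPP, i.e.\ communication-free Petri nets): it is complete for the Ackermannian class~$\Fw$. This raises the lower bound from PSPACE, and hardness holds already for totally normed processes. The matching upper bound holds for all BPP. It comes from a forward search with a limited amount of weakening, a method that we borrow from substructural proof theory. The same arguments show that weak bisimilarity of totally normed BPP, known to be decidable since 1996, is $\Fw$-complete as well. Finally, although both equivalences are definable in Presburger arithmetic, no algorithm can find the definition.
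\end{abstract}

\section{Introduction}

A process is a system described by the actions that it can perform. To verify it, one often compares it with a second process that serves as its specification. The standard notion of sameness is \emph{bisimilarity}: every step of either process can be answered by the other, and the resulting processes are again bisimilar.

The \emph{basic parallel processes} (BPP) are one of the simplest models of concurrency with infinitely many states. A process is a multiset of tokens. A rule $A\step{a}\zeta$ lets a token~$A$ perform the action~$a$ and turn into the multiset~$\zeta$. Tokens never communicate. A BPP is \emph{normed} if every token can eventually disappear, and \emph{totally normed} if, in addition, no token can disappear without a visible action.

When all actions are visible, the complexity of bisimilarity on BPP is known. It is PSPACE-complete~\cite{Jan03,Srb02}, and polynomial in the normed case~\cite{HJM96}. However, an implementation also takes internal steps, labelled by the \emph{silent} action~$\tau$, and the comparison should ignore them. \emph{Weak bisimilarity}~$\approx$ allows any silent steps in an answer. \emph{Branching bisimilarity}~$\simeq$ is stricter: the silent steps that prepare an answer must leave the behaviour unchanged.

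A small example shows what silent steps can do. Consider the rules
\begin{equation}\label{eq-intro}
X\step{x}X \qquad X\step{\tau}G \qquad X\step{g}0 \qquad G\step{g}0 .
\end{equation}
The step $X\step{\tau}G$ gives up the ability to perform~$x$. This loss is observable, so $X\not\simeq G$. Next to a second copy of~$X$ it is not observable, and in fact $X+X\simeq X+G$. So a process may carry a resource that it can silently discard, much as a sequent may carry a hypothesis introduced by weakening. Whether the resource matters depends on the context, and once it stops mattering it does not matter in any larger context.

Czerwi\'nski, Hofman and Lasota~\cite{CHL11} proved that branching bisimilarity is decidable on normed BPP. Hirshfeld~\cite{Hir96} had proved that weak bisimilarity is decidable on totally normed BPP. Neither proof gives a complexity bound. The best lower bound known to us for either equivalence, even on arbitrary BPP, is PSPACE~\cite{Srb02,Srb03}. Yin \textit{et al.}~\cite{YFHHT14} ask for the complexity of the decidable cases of branching bisimilarity. For the sequential counterpart of normed BPP, namely normed BPA, the answer is EXPTIME-completeness~\cite{HH15}. For BPP the question has remained open.

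\textbf{This paper} answers it. Branching bisimilarity of BPP is $\Fw$-complete, and so it has no primitive recursive algorithm. The same classification holds for normed BPP, for totally normed BPP, and for weak bisimilarity of totally normed BPP (Thm.~\ref{thm-main}). For the upper bound we build a bisimulation forwards from the input pair, after proving that an answer never needs more than a limited amount of weakening. For the lower bound we show that the set of contexts in which the step $X\step{\tau}G$ is unobservable can encode the reachability set of a lossy counter machine.

Related work: the closest result is the \emph{small response property} of normed BPP~\cite{CHL11}. Our Lem.~\ref{lem-thin} is a statement of this kind, with a different proof that does not assume normedness. Esparza~\cite{Esp97} showed that weak bisimilarity of BPP is semidecidable, by guessing a Presburger definition of a bisimulation; our search uses his way of checking such a definition. Further classes with decidable weak bisimilarity are given in~\cite{Sti01,HT12}. Dickson's lemma has been used for BPP since~\cite{CHM93}, and Jan\v{c}ar and Schmitz~\cite{JS19} applied a length function theorem to bisimilarity of first-order grammars. Our reduction belongs to the family of Defender's forcing arguments~\cite{JS08}. Its intermediate model is a communication-free net with inhibitor arcs, cf.~\cite{CWY09}.

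Three points deserve a longer comment.

\subsubsection*{Weakening and well-quasi-orderings}
The plan of the upper bound is due to Balasubramanian, Lang and Ramanayake~\cite{BLR21}, who used it for hypersequent calculi with weakening. They saturate a finite set forwards and show that \emph{thin} inferences, in which the weakening is bounded, suffice. A well-quasi-ordering stops the saturation, and a length function theorem bounds its duration. We saturate a set of equations between processes. The role of weakening is played by tokens that an answering process generates silently and could discard again. The work lies in bounding their number.

\subsubsection*{Complexity}
Bounds obtained from well-quasi-orderings are often far from optimal, and there is reason to suspect this here: independent tokens seem unable to test one another. The reduction shows that bisimilarity performs the test for them. Spoiler, the player who tries to tell two processes apart, moves a token and leaves a mark. Duplicator may answer with a move that omits the mark and removes the original difference between the two sides. She gets away with this exactly when some other token makes the mark redundant. Spoiler's move is therefore subject to a zero test.

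\subsubsection*{Totally normed processes}
A PSPACE upper bound for both equivalences on totally normed BPP was stated in~\cite{FL09}. It rests on unique decomposition into primes, and Luttik~\cite{Lut16} later showed that totally normed processes need not have unique decompositions. The identity $X+X\simeq X+G$ is a failure of this kind. Our lower bound is built from such identities, and it shows that the stated bound cannot be recovered by another argument.

\section{Preliminaries}

\subsection{Basic definitions from process theory}

A \emph{BPP}~$\Delta$ consists of a finite set~$V$ of \emph{variables} and a finite set of \emph{rules} $A\step{a}\zeta$, where $A\in V$, $a$ is an action and $\zeta\in\nn^V$. The action~$\tau$ is \emph{silent} and the others are \emph{visible}.

A \emph{process} is an element of~$\nn^V$, written as a sum of variables. Each occurrence of a variable is a \emph{token}, $|\alpha|$ is the number of tokens of~$\alpha$, and $0$ is the empty process. For $U\subseteq V$, the processes with all their tokens in~$U$ form~$\nn^U$. The componentwise ordering is written~$\le$. By \emph{Dickson's lemma} it is a well-quasi-ordering: every infinite sequence of processes has $\alpha_i\le\alpha_j$ for some $i<j$.

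A rule $A\step{a}\zeta$ yields the \emph{steps} $\alpha+A\step{a}\alpha+\zeta$. The reflexive transitive closure of $\step{\tau}$ is written~$\Ra$. We write $\alpha\wstep{a}\beta$ for $\alpha\Ra\cdot\step{a}\cdot\Ra\beta$ if $a$ is visible, and for $\alpha\Ra\beta$ if $a=\tau$. Tokens move independently. Thus if $\alpha_1+\dots+\alpha_n\Ra\beta$, then $\beta=\beta_1+\dots+\beta_n$ with $\alpha_i\Ra\beta_i$, and the steps of different summands can be taken in any order.

The BPP is \emph{normed} if every variable has a path to~$0$. It is \emph{totally normed} if, in addition, no variable satisfies $A\Ra 0$. The size $\langle\Delta\rangle$ is the number of symbols in~$\Delta$, with processes written in unary. We put
\[
d=\max\bigl(\{2\}\cup\{|\zeta| : A\step{a}\zeta \text{ is a rule}\}\bigr),\qquad C=d^{|V|}.
\]

\begin{definition}
A \emph{challenge} for the pair $(\alpha,\beta)$ is a step $\alpha\step{a}\alpha'$. A \emph{branching answer} to it is one of the following sets of pairs:
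\begin{itemize}
\item $\{(\alpha',\beta)\}$, provided that $a=\tau$;
\item $\{(\alpha,\beta''),(\alpha',\beta')\}$, where $\beta\Ra\beta''\step{a}\beta'$.
\end{itemize}
A \emph{weak answer} is a set $\{(\alpha',\beta')\}$ with $\beta\wstep{a}\beta'$.

A symmetric relation~$R$ is a \emph{branching (weak) bisimulation} if every challenge for a pair in~$R$ has a branching (weak) answer contained in~$R$. The largest branching bisimulation is~$\simeq$ and the largest weak bisimulation is~$\approx$.
\end{definition}

We use the following standard facts~\cite{GW96,Bas96}. Both $\simeq$ and $\approx$ are \emph{congruences}, i.e.\ equivalence relations compatible with~$+$, and ${\simeq}\subseteq{\approx}$. Moreover $\simeq$ has the \emph{stuttering property}: if $\alpha\Ra\beta\Ra\gamma$ and $\alpha\simeq\gamma$, then $\alpha\simeq\beta$.

A silent step $\alpha\step{\tau}\alpha'$ is \emph{inert} if $\alpha\simeq\alpha'$. By stuttering, a non-inert silent step is answered by inert steps followed by a single non-inert step. Hence:
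\begin{equation}\label{eq-transfer}
\parbox{0.85\textwidth}{if $\alpha\simeq\beta$ and $\alpha\Ra\alpha'$ with $r$ non-inert steps, then $\beta\Ra\beta'$ with $r$ non-inert steps for some $\beta'\simeq\alpha'$.}
\end{equation}
Write $\alpha\succeq\beta$ if $\alpha\Ra\beta'$ for some $\beta'\simeq\beta$. By~\eqref{eq-transfer} this is a quasi-ordering. It contains $\simeq$ and $\Ra$ and is compatible with~$+$. By stuttering, $\alpha\succeq\beta\succeq\alpha$ implies $\alpha\simeq\beta$.

We study two decision problems.
\begin{center}
\begin{tabular}{ll}
\Br: & given a BPP and $\alpha_0,\beta_0$, is $\alpha_0\simeq\beta_0$?\\
\Wk: & given a totally normed BPP and $\alpha_0,\beta_0$, is $\alpha_0\approx\beta_0$?
\end{tabular}
\end{center}
When an argument covers both, $\sim$ stands for the relevant equivalence, and the words `answer' and `bisimulation' are read accordingly.

\subsection{Definability in Presburger arithmetic}

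A \emph{linear set} has the form $\{\beta_0+\sum_i n_i\pi_i : n_i\in\nn\}$, with a \emph{base}~$\beta_0$ and finitely many \emph{periods}~$\pi_i$. For a finite set~$S$ of pairs of processes, let $\equiv_S$ be the least congruence containing~$S$.

\begin{theorem}\label{thm-presburger}
Each of the following can be computed in primitive recursive time.
\begin{enumerate}[(i)]
\item From $\Delta$, a Presburger formula defining $\Ra$ \emph{\cite{Esp97}}.
\item From $S$, a Presburger formula defining $\equiv_S$ \emph{\cite{Ler22}}.
\item From a Presburger formula, a representation of its solutions as a finite union of linear sets \emph{\cite{GS66,Opp78}}.
\end{enumerate}
\end{theorem}
Item~(ii) is stated in~\cite{Ler22} for the mutual reachability relation of a Petri net. For the net whose transitions are the pairs in $S\cup S^{-1}$, that relation is~$\equiv_S$.

\section{Processes with silent steps: the forward search}

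\subsection{Limiting the amount of weakening}

A challenge can have infinitely many answers, since silent steps can generate arbitrarily many tokens. The aim of this subsection is to show that small answers suffice.

Let $\Omega(\alpha)$ be the set of variables whose multiplicity is unbounded among the processes $\beta\simeq\alpha$. There is a number $B(\alpha)$ such that each of these processes has at most $B(\alpha)$ tokens outside $\Omega(\alpha)$. We shall never need to compute $\Omega(\alpha)$ or~$B(\alpha)$.

\begin{lemma}\label{lem-omega}
\begin{enumerate}[(i)]
\item Let $A\in\Omega(\alpha)$ and $\alpha\step{a}\alpha'$. There is $\eta\in\nn^{\Omega(\alpha')}$ with $A\Ra\eta$ and $\alpha+\eta\simeq\alpha+A$.
\item $\alpha+\delta\simeq\alpha$ iff $\delta\in\nn^{\Omega(\alpha)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) If the step is silent and inert, take $\eta=A$. Otherwise choose $\beta\simeq\alpha$ with at least $n=B(\alpha')+2$ copies of~$A$. There is an answer $\beta\Ra\beta''\step{a}\beta'$ with $\beta''\simeq\alpha$ and $\beta'\simeq\alpha'$. Let $n$ copies of~$A$ evolve into the summands $\eta_1,\dots,\eta_n$ of~$\beta''$. At most one of these supplies the token that performs~$a$, and the others are disjoint summands of~$\beta'$. Hence one of them, say~$\eta$, lies in $\nn^{\Omega(\alpha')}$. Taking its steps first gives $\beta\Ra\beta-A+\eta\Ra\beta''$. By stuttering $\beta-A+\eta\simeq\beta$. Add~$A$ to both sides and use $\beta\simeq\alpha$.

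(ii) If $\alpha+\delta\simeq\alpha$, then $\alpha+n\delta\simeq\alpha$ for all~$n$, so $\delta\in\nn^{\Omega(\alpha)}$. For the converse, let $\alpha\mathrel{R}\beta$ mean that $\alpha+\delta\simeq\beta$ and $\beta+\delta'\simeq\alpha$ for some $\delta,\delta'$. This is an equivalence relation containing~$\simeq$. We claim that
\begin{equation}\label{eq-green}
\alpha\mathrel{R}\alpha+\delta \quad\text{iff}\quad \delta\in\nn^{\Omega(\alpha)} .
\end{equation}
Left to right follows from the direction already proved. For right to left, let $A\in\Omega(\alpha)$. Dickson's lemma gives $\beta_1\le\beta_2$, both equivalent to~$\alpha$, such that $\beta_2-\beta_1$ contains~$A$. Then $\alpha+(\beta_2-\beta_1)\simeq\alpha$. Summing such differences over the tokens of~$\delta$ gives $\alpha+\delta+\delta'\simeq\alpha$ for some~$\delta'$.

It remains to show that $R$ is a branching bisimulation. Let $\alpha\mathrel{R}\beta$ and $\alpha\step{a}\alpha'$. By~\eqref{eq-green}, $\beta\simeq\alpha+\delta$ with $\delta\in\nn^{\Omega(\alpha)}$. Apply~(i) to each token of~$\delta$ to obtain $\eta\in\nn^{\Omega(\alpha')}$ with $\beta\simeq\alpha+\eta$. Then $\beta$ has an answer within~$\simeq$ to the step $\alpha+\eta\step{a}\alpha'+\eta$. We have $\alpha\mathrel{R}\alpha+\eta$, and $\alpha'\mathrel{R}\alpha'+\eta$ by~\eqref{eq-green}. So the same steps of~$\beta$ answer $\alpha\step{a}\alpha'$ within~$R$.
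\end{proof}

\begin{definition}
The process $\delta$ is \emph{removable at}~$\alpha$ if $\alpha+\delta\succeq\alpha$.
\end{definition}
Adding a removable process is our analogue of weakening. Note that it may change the equivalence class.

\begin{lemma}\label{lem-removable}
\begin{enumerate}[(i)]
\item If $\alpha+\delta+\theta\succeq\alpha$ for some~$\theta$, then $\delta$ is removable at~$\alpha$.
\item If $\delta$ is removable at~$\alpha$, then it is removable at every $\alpha+\beta$, and at every $\alpha'$ with $\alpha\step{a}\alpha'$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $n=B(\alpha)+1$. Iterating the hypothesis gives $\alpha+n\delta+n\theta\Ra\beta$ for some $\beta\simeq\alpha$. One of the $n$ copies of~$\delta$ evolves into some $\eta\in\nn^{\Omega(\alpha)}$. By Lem.~\ref{lem-omega}(ii), $\alpha+\delta\Ra\alpha+\eta\simeq\alpha$.

(ii) The first claim is compatibility with~$+$. For the second, the proof of~(i) gives $\delta\Ra\eta\in\nn^{\Omega(\alpha)}$, and Lem.~\ref{lem-omega}(i) gives $\eta\Ra\eta'\in\nn^{\Omega(\alpha')}$. Hence $\alpha'+\delta\Ra\alpha'+\eta'\simeq\alpha'$.
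\end{proof}

A \emph{pump} is a silent path of the form $\beta\Ra\beta+\eta$.

\begin{lemma}\label{lem-pumps}
If $\alpha\Ra\beta$, then some silent path from $\alpha$ to~$\beta$ is a concatenation of pumps and at most $C|\alpha|$ further steps.
\end{lemma}
\begin{proof}
It suffices to treat a single token~$A$. View $A\Ra\beta$ as a derivation tree, and let $j$ be the number of variables in the tree. We show by induction on~$j$ that $d^j-1$ further steps suffice. Choose a node labelled~$A$ with no proper descendant labelled~$A$. The part of the tree outside the subtree of this node is a pump $A\Ra A+\eta$; perform it first. If no rule is applied at the node, we are done. Otherwise apply its rule. This leaves at most $d$ subtrees, none containing~$A$, and $1+d(d^{j-1}-1)\le d^j-1$.
\end{proof}

The next lemma is the heart of the upper bound. Its bound depends on neither $\gamma$ nor~$\delta$.

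\begin{lemma}[limited weakening]\label{lem-limited}
Let $\delta$ be removable at~$\gamma$, and let $\gamma+n\delta\simeq\alpha$. If $C|\alpha|\le r\le n$, then $\gamma+r\delta\simeq\alpha$.
\end{lemma}
\begin{proof}
Write $\beta\sqsupseteq\beta'$ if $\beta+s\delta\succeq\beta'$ for some $s\ge 0$. This is a quasi-ordering containing~$\succeq$. Let $I=\{\beta : \beta\sqsupseteq\gamma\sqsupseteq\beta\}$. Then $\alpha,\gamma\in I$, and a silent path between two members of~$I$ stays in~$I$. By Lem.~\ref{lem-removable}(i),
\begin{equation}\label{eq-rem}
\beta+\eta\sqsupseteq\beta\quad\text{implies}\quad\beta+\eta\succeq\beta .
\end{equation}

$\blacktriangleright$ \emph{There is $\mu\in I$ with $\gamma\Ra\mu$ such that $\mu\Ra\mu'\in I$ implies $\mu'\simeq\mu$.}

Otherwise there is an infinite sequence $\gamma=\mu_0\Ra\mu_1\Ra\cdots$ in~$I$ with $\mu_i\not\simeq\mu_{i+1}$ for all~$i$. By Dickson's lemma $\mu_j=\mu_i+\eta$ for some $i<j$. Now~\eqref{eq-rem} gives $\mu_j\succeq\mu_i\succeq\mu_{i+1}\succeq\mu_j$, so $\mu_i\simeq\mu_{i+1}$. This is a contradiction.

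$\blacktriangleright$ \emph{Some silent path from $\alpha$ to the class of~$\mu$ has at most $r$ non-inert steps.}

Since $\alpha\succeq\gamma\succeq\mu$, a silent path to this class exists. Take it in the form given by Lem.~\ref{lem-pumps}. It stays in~$I$. So each pump $\beta\Ra\beta+\eta$ on it satisfies $\beta+\eta\succeq\beta$ by~\eqref{eq-rem}. Hence $\beta+\eta\simeq\beta$, and all the steps of the pump are inert. At most $C|\alpha|\le r$ steps remain.

$\blacktriangleright$ \emph{$\mu+r'\delta\succeq\alpha$ for some $r'\le r$.}

Since $\mu\sqsupseteq\alpha$, there are $s$ and $\beta_0\simeq\alpha$ with $\mu+s\delta\Ra\beta_0$. By the previous claim and~\eqref{eq-transfer}, this continues as
\[
\beta_0\step{\tau}\beta_1\step{\tau}\cdots\step{\tau}\beta_\ell\simeq\mu
\]
with $r'\le r$ non-inert steps. Every $\beta_i$ is in~$I$. Following the tokens, $\beta_i$ is the sum of a process~$\mu_i$ with $\mu\Ra\mu_i$ and of $s$ silent descendants of~$\delta$. We have $\gamma\Ra\mu_i$ and $\mu_i+s\delta\Ra\beta_i$. So $\mu_i\in I$, and $\mu_i\simeq\mu$ by the choice of~$\mu$. Therefore every step taken in the summand~$\mu_i$ is inert.

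A non-inert step thus has the form $\beta_i=\rho+\sigma\step{\tau}\rho+\sigma'=\beta_{i+1}$, where $\delta\Ra\sigma$ and $\mu+(s-1)\delta\Ra\rho$. Then $\rho+\sigma'\sqsupseteq\mu\sqsupseteq\rho$, and~\eqref{eq-rem} gives $\beta_{i+1}\succeq\rho$. Hence $\beta_{i+1}+\delta\succeq\rho+\sigma=\beta_i$. In words, one copy of~$\delta$ undoes one non-inert step. Going back along the path yields $\beta_\ell+r'\delta\succeq\beta_0$, which is the claim.

Finally, since $\delta$ is removable at~$\gamma$,
\[
\alpha\simeq\gamma+n\delta\succeq\gamma+r\delta\succeq\gamma+r'\delta\succeq\mu+r'\delta\succeq\alpha .
\]
So all these processes are equivalent.
\end{proof}

\begin{lemma}\label{lem-thin}
There is a primitive recursive function~$f$ with the following property, for each of the two problems. If $\alpha\sim\beta$, then every challenge for $(\alpha,\beta)$ has an answer contained in~$\sim$ whose processes have at most $f(\langle\Delta\rangle+|\alpha|+|\beta|)$ tokens.
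\end{lemma}
\begin{proof}
Let the challenge be $\alpha\step{a}\alpha'$, so that $|\alpha'|\le|\alpha|+d$.

$\blacktriangleright$ \Br. An answer of the first form is small already. So suppose that $\beta\Ra\beta''\step{a}\beta'$ with $\beta''\simeq\alpha$ and $\beta'\simeq\alpha'$. By Thm.~\ref{thm-presburger}, $\beta''$ lies in a linear set of silent descendants of~$\beta$ whose description has primitive recursive size. Move one copy of each period used by~$\beta''$ into the base, and then discard the periods with coefficient zero. This gives
\[
\beta''=\beta_0+\textstyle\sum_i n_i\pi_i \qquad (n_i\ge 1),
\]
where $\beta_0$ contains every variable of~$\beta''$, and $\beta\Ra\beta_0+\sum_i m_i\pi_i$ for all $m_i\ge0$. In particular $\beta_0\step{a}\beta_0'$ with $\beta'=\beta_0'+\sum_i n_i\pi_i$.

We have $\beta''\simeq\beta\Ra\beta_0$. By Lem.~\ref{lem-removable}, each $\pi_i$ is removable at~$\beta_0$, at~$\beta_0'$, and at every process that contains one of them. Let $r=C(|\alpha|+d)$. Replace each $n_i$ in turn by $\min(n_i,r)$. By Lem.~\ref{lem-limited} with $\delta=\pi_i$, this changes neither the class of~$\beta''$ nor the class of~$\beta'$. The result is still an answer, and its size has a primitive recursive bound.

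$\blacktriangleright$ \Wk. Let $\|\gamma\|$ be the least number of visible actions on a path from $\gamma$ to~$0$. This function is additive. For a variable~$A$ we have $1\le\|A\|\le C$, because a smallest derivation of~$0$ repeats no variable along a branch. Only $0$ is weakly bisimilar to~$0$, so $\|\cdot\|$ is invariant under~$\approx$. Hence every $\beta'\approx\alpha'$ satisfies $|\beta'|\le\|\beta'\|=\|\alpha'\|\le C|\alpha'|$.
\end{proof}

Call an answer \emph{thin} if it obeys the bound in Lem.~\ref{lem-thin}.

\subsection{The sequence $(S_i)$: completeness and stability}

A \emph{defect} of a finite set~$S$ of pairs is a pair in~$\equiv_S$ together with a challenge for it that has no answer contained in~$\equiv_S$. So $\equiv_S$ is a bisimulation iff $S$ has no defect.

\begin{definition}[forward search]\label{def-search}
Put $S_0=\{(\alpha_0,\beta_0)\}$. Given $S_i$, proceed as follows.
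\begin{itemize}
\item If $S_i$ has no defect, accept.
\item Otherwise compute one defect. If its challenge has no thin answer, reject. If it has, choose a thin answer~$T$ nondeterministically and put $S_{i+1}=S_i\cup T$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem-step}
One round of the search, including the finite list of possible sets~$S_{i+1}$, can be computed from $\Delta$ and~$S_i$ in primitive recursive time.
\end{lemma}
\begin{proof}
By Thm.~\ref{thm-presburger}(i) and~(ii), the defects $(\alpha,\beta,\alpha')$ with a given action form a Presburger definable set. By~(iii) we can test it for emptiness and find a member. The thin answers are found by testing the finitely many processes within the size bound.
\end{proof}

\begin{lemma}\label{lem-complete}
If some run of the search accepts, then $\alpha_0\sim\beta_0$. If $\alpha_0\sim\beta_0$, then some run never rejects.
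\end{lemma}
\begin{proof}
An accepting run ends with a bisimulation that contains $(\alpha_0,\beta_0)$. For the second claim, maintain $S_i\subseteq{\sim}$. As $\sim$ is a congruence, this gives ${\equiv_{S_i}}\subseteq{\sim}$. By Lem.~\ref{lem-thin}, the challenge of any defect then has a thin answer contained in~$\sim$.
\end{proof}

A sequence $\lambda_0,\lambda_1,\dots$ in $\nn^V$ is \emph{bad} if $\lambda_i\not\le\lambda_j$ whenever $i<j$. The next proof is the usual argument with leading terms from the theory of Gr\"obner bases.

\begin{lemma}[stability]\label{lem-stable}
For every run $S_0,S_1,\dots$ there is a bad sequence with one term~$\lambda_i$ for each set $S_{i+1}$ of the run, such that $|\lambda_i|\le|\sigma|$ for some process~$\sigma$ occurring in~$S_{i+1}$. In particular every run is finite.
\end{lemma}
\begin{proof}
Order the processes by number of tokens, breaking ties lexicographically. This is a well-ordering compatible with~$+$. Let $N_i$ be the set of processes that are not least in their $\equiv_{S_i}$-class. Each $N_i$ is upward closed under~$\le$, and $N_i\subseteq N_{i+1}$.

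Since $S_{i+1}$ repairs a defect, it contains a pair $(\sigma,\sigma')$ outside~$\equiv_{S_i}$. The least members of the $\equiv_{S_i}$-classes of $\sigma$ and~$\sigma'$ are distinct. Let $\lambda_i$ be the greater of the two. Then $\lambda_i\in N_{i+1}\setminus N_i$ and $|\lambda_i|\le\max(|\sigma|,|\sigma'|)$. For $i<j$ we have $\lambda_i\in N_j$ and $\lambda_j\notin N_j$, so $\lambda_i\not\le\lambda_j$. By Dickson's lemma the sequence is finite.
\end{proof}

The runs form a finitely branching tree with no infinite branch. So the tree is finite, and by Lem.~\ref{lem-complete} it has an accepting leaf iff $\alpha_0\sim\beta_0$.

\section{Complexity upper bounds}

Bad sequences can be arbitrarily long, but not if their terms grow at a prescribed rate. Let $h:\nn\to\nn$ be monotone with $h(x)>x$. A sequence $\lambda_0,\lambda_1,\dots$ in $\nn^k$ is \emph{$(h,n)$-controlled} if no coordinate of $\lambda_i$ exceeds $h^i(n)$.

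\subsection*{The class $\Fw$}

Put $F_0(x)=x+1$, $F_{j+1}(x)=F_j^{x+1}(x)$ and $F_\omega(x)=F_{x+1}(x)$. The function $F_\omega$ is a version of Ackermann's function. The class $\Fw$ consists of the problems decidable in time $F_\omega(p(n))$ for some primitive recursive~$p$. Hardness refers to primitive recursive many-one reductions, and an $\Fw$-hard problem is not primitive recursive. The class is closed under complement. It does not change if we allow nondeterminism, or apply a primitive recursive function to the time bound. See~\cite{Sch16} for these facts.

\begin{theorem}[\cite{FFSS11,Sch16}]\label{thm-length}
For every primitive recursive~$h$ there is a primitive recursive~$p$ such that every $(h,n)$-controlled bad sequence in~$\nn^k$ has length at most $F_\omega(p(n+k))$.
\end{theorem}

\subsection*{The length of the forward search}

Let $n$ be the size of the input, and let $s_i$ be the size of $(\Delta,S_i)$. By Lem.~\ref{lem-step} there is a fixed primitive recursive~$h$, which we may take to be monotone with $h(x)>x$, such that $s_0\le h(n)$ and $s_{i+1}\le h(s_i)$. The bad sequence of Lem.~\ref{lem-stable} satisfies $|\lambda_i|\le s_{i+1}\le h^{i}(h^2(n))$. So it is $(h,h^2(n))$-controlled, and its dimension is $|V|\le n$.

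By Thm.~\ref{thm-length}, the number~$\ell$ of rounds in any run is at most $F_\omega(p'(n))$ for a fixed primitive recursive~$p'$. The time spent by the run is primitive recursive in $\ell$ and~$n$. This proves:

\begin{theorem}\label{thm-upper}
\Br\ and \Wk\ are in $\Fw$.
\end{theorem}

\section{Complexity lower bounds}

A \emph{lossy counter machine} has a finite set~$Q$ of states, an initial state~$q_0$, a finite set~$U$ of counters, and instructions $(q,\mathit{op},q')$. The operation $\mathit{op}$ increments a counter, decrements a positive counter, or tests a counter for zero. A configuration is a pair $(q,v)\in Q\times\nn^U$. A step executes an instruction or \emph{loses} one unit of some counter. Let $\Reach$ be the set of configurations reachable from $(q_0,0)$.

\begin{theorem}\label{thm-lossy}
For lossy counter machines:
\begin{enumerate}[(i)]
\item deciding whether $(q,0)\in\Reach$ for a given state~$q$ is $\Fw$-hard \emph{\cite{Urq99,Schn10,Sch16}};
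\item it is undecidable whether $\Reach$ is finite \emph{\cite{May03}}.
\end{enumerate}
\end{theorem}

We first run the machine backwards in a net whose tokens cannot synchronise but can test each other for absence. Then we express these tests by bisimilarity.

\subsection{From counter machines to guarded nets}

\begin{definition}\label{def-net}
A \emph{guarded net} has a finite set~$P$ of \emph{places} with a distinguished place~$w$, and finitely many \emph{transitions}. A transition~$t$ has an input $A_t\in P$, an output $\delta_t\in\nn^P$ and a guard $Z_t\subseteq P$. We require that:
\begin{itemize}
\item no token of $\delta_t$ is in~$Z_t$;
\item exactly one transition~$t_w$ has input~$w$; its output is~$0$, and $w\in Z_{t_w}$;
\item for $t\ne t_w$, the guard $Z_t$ contains neither $w$ nor~$A_t$.
\end{itemize}
A \emph{marking} is an element of~$\nn^P$. The transition~$t$ \emph{fires} from $\nu+A_t$ to $\nu+\delta_t$ if no token of~$\nu$ is in~$Z_t$. A marking is \emph{clearable} if some firing sequence leads from it to~$0$.
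\end{definition}
A token~$w$ can be removed only when there is no other. So a clearable marking contains at most one~$w$.

Fix a lossy counter machine. The places of its net are the states, the counters, $w$, and a place~$p_i$ for each increment instruction~$i$. Let $L$ be the set of \emph{control places}, i.e.\ the states and the~$p_i$. The transitions are as follows.
\begin{center}
\begin{tabular}{l|l|l}
for each & transition & guard\\ \hline
state $q$ and counter $u$ & $q\to q+u$ & $\emptyset$\\
instruction $(q,\mathrm{dec}\ u,q')$ & $q'\to q+u$ & $\emptyset$\\
instruction $(q,\mathrm{zero}\ u,q')$ & $q'\to q$ & $\{u\}$\\
instruction $i=(q,\mathrm{inc}\ u,q')$ & $q'\to p_i$ & $\emptyset$\\
 & $u\to w$ & $L\setminus\{p_i\}$\\
 & $p_i\to q$ & $\emptyset$\\ \hline
(once) & $w\to 0$ & $\{w\}\cup(L\setminus Q)$\\
(once) & $q_0\to 0$ & $U$
\end{tabular}
\end{center}
The requirements of Def.~\ref{def-net} are met.

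\begin{lemma}\label{lem-net}
$(q,v)\in\Reach$ iff the marking $q+v$ is clearable.
\end{lemma}
\begin{proof}
The marking $q_0$ is clearable, and the net can undo every step of the machine. Indeed, the first three rows undo a loss, a decrement and a zero test. An increment is undone by firing $q'\to p_i$, $u\to w$, $p_i\to q$ and $w\to0$ in this order. This proves left to right.

Conversely, consider a firing sequence from $q+v$ to~$0$. It must fire $q_0\to0$. Until then there is exactly one control token, and at that moment all counters are empty. Read each marking up to that moment whose control token is a state as a configuration, ignoring~$w$. The last one is $(q_0,0)$. We show that each of these configurations is reachable in the machine from the next.

While the control token is a state, no transition $u\to w$ can fire. So each firing undoes one step of the machine, or removes~$w$, or starts a visit to some~$p_i$. During this visit, the only other transition that can fire is the transition $u\to w$ belonging to~$i$. It fires at most once, since $w$ cannot be removed during the visit and every marking of the sequence is clearable. If it fires, the visit undoes the increment~$i$. If it does not, the visit undoes this increment followed by a loss.
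\end{proof}

\subsection{From guarded nets to processes}

Fix a guarded net. We define two BPPs, $\Delta_\approx$ for weak bisimilarity and $\Delta_\simeq$ for branching bisimilarity. They differ only in their treatment of~$w$. From now on $\sim$ means $\approx$ in~$\Delta_\approx$ and $\simeq$ in~$\Delta_\simeq$.

The variables of $\Delta_\approx$ are the places and the following \emph{tags}: the blank tag~$G$, and the \emph{marked} tags $X$ and $Y_A$ for $A\in P$. A marked tag~$F$ has its own action~$a_F$, which is $x$ for~$X$ and $y_A$ for~$Y_A$. The tags have the rules from~\eqref{eq-intro}:
\[
G\step{g}0\qquad F\step{g}0\qquad F\step{\tau}G\qquad F\step{a_F}F \qquad(F\text{ marked}).
\]
The places $A\in P$ have the rules
\[
A\step{x}A\qquad A\step{y_A}A\qquad\text{and, if $A\neq w$,}\qquad A\step{e}Y_A+X .
\]
Finally, each transition~$t$ is used as a visible action. Let $\kappa_t$ be the sum of the tags~$Y_A$ for $A\in Z_t\cup\{A_t\}$, each taken once. The rules for~$t$ are
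\begin{align*}
A_t&\step{t}\delta_t+\kappa_t &&\text{(the \emph{honest} rule),}\\
A_t&\step{t}\delta_t+\kappa_t-Y_Z+X &&\text{(the \emph{cheating} rule for $Z$, where $Z\in Z_t$).}
\end{align*}

To obtain $\Delta_\simeq$, delete the cheating rule for~$w$. Delete the variable~$Y_w$ and its rules, and put $G$ in its place in $\kappa_{t_w}$ and in the remaining rules for~$t_w$. Then add a variable~$w'$, which is not a place, with the rules $w\step{\tau}w'$ and $w'\step{x}w'$ and
\[
w'\step{t_w}\zeta\qquad w'\step{t_w}\zeta-G+X\qquad\text{for each rule }w\step{t_w}\zeta .
\]

Both BPPs are totally normed. Every variable reaches~$0$ by using $e$, $t_w$ and~$g$, and silent rules preserve the number of tokens. Silent rules also never create a place or a marked tag. Hence:
\begin{equation}\label{eq-y}
\text{a process has a $\wstep{y_A}$ path iff it contains $A$ or $Y_A$.}
\end{equation}
Equivalent processes agree on this property.

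\begin{example}
Let $t$ have input~$q$, output~$0$ and guard~$\{u\}$. Challenge the pair $(q+X,\,q+G)$ with the honest rule, which leads to $Y_q+Y_u+X$. The honest answer $Y_q+Y_u+G$ cannot perform~$x$. The cheating answer $Y_q+X+G$ cannot perform~$y_u$. So the two processes are inequivalent. Now add a token~$u$ to both. The next lemma gives $u+Y_u\sim u+G$, so the cheating answer succeeds.
\end{example}

\begin{lemma}\label{lem-identities}
\begin{enumerate}[(i)]
\item $F+F\sim F+G$ for every marked tag~$F$.
\item $A+Y_A\sim A+G$ for every place $A\ne w$.
\item $w'+X\simeq w'+G$ in $\Delta_\simeq$.
\item $w+w+X\sim w+w+G$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use the following criterion. Let $F$ be marked and $\alpha\step{a_F}\alpha$. Suppose that for every step $\alpha\step{a}\alpha'$ with $\alpha'\ne\alpha$, the challenge $\alpha+F\step{a}\alpha'+F$ is matched by $\alpha+G$ up to~$\sim$ with a single $a$-step (or with no step, if $a=\tau$). Then $\alpha+F\sim\alpha+G$.

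To see this, add the pair and its converse to~$\sim$; the result is a bisimulation. A step of $\alpha+G$ is answered by $F\step{\tau}G$ followed by the same step. As for $\alpha+F$, the step $F\step{g}0$ is answered by $G\step{g}0$, and $F\step{\tau}G$ by doing nothing. A loop of $F$ or of~$\alpha$ is answered by a loop of~$\alpha$. The hypothesis covers the remaining steps.

(i) Take $\alpha=F$. The step $F+F\step{g}F$ is matched by $G\step{g}0$, and $F+F\step{\tau}F+G$ by doing nothing.

(ii) Take $\alpha=A$. Every rule of~$A$ other than a loop produces~$Y_A$; here we use $A_t\notin Z_t$. Match it by the same rule and apply~(i).

(iii) Take $\alpha=w'$. The rule with output~$\zeta$ is matched by the rule with output $\zeta-G+X$, and both sides become $\zeta+X$. The rule with output $\zeta-G+X$ is matched by itself, using~(i).

(iv) \emph{In $\Delta_\simeq$.} By~(iii) it suffices to show that $w+w\simeq w+w'$. Add this pair and its converse to~$\simeq$. A step of $w+w'$ is answered by $w\step{\tau}w'$ followed by the same step. As for $w+w$, a loop is answered by the same loop of~$w$, and $w\step{\tau}w'$ by doing nothing. A step $w\step{t_w}\zeta$ is answered by $w'\step{t_w}\zeta$, and both sides become $w+\zeta$.

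\emph{In $\Delta_\approx$.} Write $Y=Y_w$ and $\kappa_{t_w}=\kappa+Y$. The outputs of~$w$ under~$t_w$ are $\kappa+Y$, $\kappa+X$, and processes that contain both $X$ and~$Y$. We first show that $w+Y\approx w+X$. Add this pair and its converse to~$\approx$. Let $\{F,F'\}=\{X,Y\}$, and consider the steps of $w+F$.
\begin{itemize}
\item Loops are answered by loops of~$w$. The steps $F\step{g}0$ and $F\step{\tau}G$ are answered by the same steps of~$F'$.
\item If $w$ produces both $X$ and~$Y$, answer with the same rule and apply~(i).
\item The result $\kappa+F'+F$ is reached from $w+F'$ in one step.
\item The result $\kappa+F+F$ is equivalent to $\kappa+F+G$ by~(i). The latter is reached by $w+F'\step{t_w}\kappa+F+F'\step{\tau}\kappa+F+G$.
\end{itemize}
So $w+Y\approx w+X$. Now apply the criterion to $\alpha=w+w$ and $F=X$. A cheating rule is matched by itself, using~(i). The honest rule leads to
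\[
w+\kappa+Y+X\;\approx\;w+\kappa+X+X\;\approx\;w+\kappa+X+G ,
\]
and $w+w+G$ reaches the last process by the cheating rule for~$w$.
\end{proof}

\begin{lemma}\label{lem-duplicator}
If the marking $\mu$ is not clearable, then $\mu+X\sim\mu+G$.
\end{lemma}
\begin{proof}
Let $R$ consist of~$\sim$, all pairs $(\mu+X+\gamma,\ \mu+G+\gamma)$ where $\mu$ is a non-clearable marking and $\gamma$ is a sum of tags, and their converses. We show that $R$ is a bisimulation. If $\mu$ contains two tokens~$w$, then the pair is in~$\sim$ by Lem.~\ref{lem-identities}(iv). So assume that it contains at most one.

A step of $\mu+G+\gamma$ is answered by $X\step{\tau}G$ followed by the same step. The steps of $\mu+X+\gamma$ are answered as follows.

$\blacktriangleright$ A step of~$\gamma$, or a loop of a place, is copied. The new pair is in~$R$.

$\blacktriangleright$ The step $X\step{g}0$ is answered by $G\step{g}0$, and $X\step{\tau}G$ by doing nothing. The loop $X\step{x}X$ is answered by the $x$-loop of any token of~$\mu$. There is such a token because $0$ is clearable.

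$\blacktriangleright$ A cheating rule, an $e$-rule, or the rule $w\step{\tau}w'$ is copied. It produces $X$ or~$w'$, so the new pair is in~$\sim$ by Lem.~\ref{lem-identities}(i) or~(iii).

$\blacktriangleright$ The honest rule for~$t$, where $\mu=\nu+A_t$. If no token of~$\nu$ is in~$Z_t$, then $t$ fires in the net, and $\nu+\delta_t$ is not clearable. Copy the step; the new pair is in~$R$, with $\gamma+\kappa_t$ in place of~$\gamma$. Otherwise $\nu$ contains some $Z\in Z_t$. Here $Z\ne w$, since $w\in Z_t$ implies $A_t=w$. Answer with the cheating rule for~$Z$. The two sides become
\[
\nu+\delta_t+\kappa_t+X+\gamma\qquad\text{and}\qquad\nu+\delta_t+(\kappa_t-Y_Z+G)+X+\gamma .
\]
They are equivalent by Lem.~\ref{lem-identities}(ii).
\end{proof}

\begin{lemma}\label{lem-spoiler}
If the marking $\mu$ is clearable, then $\mu+X+nG\not\sim\mu+(n+1)G$ for every $n\ge0$.
\end{lemma}
\begin{proof}
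Induction on the length of a firing sequence from $\mu$ to~$0$. If $\mu=0$, then only the first process can perform~$x$.

Otherwise let the sequence begin by firing~$t$ from $\mu$ to~$\mu'$. Both markings are clearable, so each contains at most one~$w$. Also, no token of~$\mu'$ is in~$Z_t$. Suppose that $\mu+X+nG\sim\mu+(n+1)G$, and challenge with the honest rule:
\[
\mu+X+nG\step{t}\lambda,\qquad\text{where }\lambda=\mu'+\kappa_t+X+nG .
\]
The answer within~$\sim$ begins with a $t$-step. Indeed, in~$\Delta_\approx$ the process $\mu+(n+1)G$ has no silent step. In~$\Delta_\simeq$ its only possible silent step is $w\step{\tau}w'$. That step is not inert by~\eqref{eq-y}, so it cannot prepare a branching answer.

The $t$-step does not use the cheating rule for any $Z\in Z_t$. Otherwise its result, and every silent descendant of it, would contain neither $Z$ nor~$Y_Z$, whereas $\lambda$ contains~$Y_Z$. This would contradict~\eqref{eq-y}. So the honest rule is used, and some silent descendant of $\rho=\mu'+\kappa_t+(n+1)G$ is equivalent to~$\lambda$.

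Let $n'=n+|\kappa_t|$ and $\lambda'=\mu'+X+n'G$. Since $\lambda\Ra\lambda'$, there is $\rho'$ with $\rho\Ra\rho'$ and $\rho'\sim\lambda'$. By~\eqref{eq-y}, the path to~$\rho'$ does not use $w\step{\tau}w'$. So $\rho'$ arises from~$\rho$ by turning some tags of~$\kappa_t$ into~$G$.

If a tag $Y_A$ remains in~$\rho'$, then $\mu'$ contains~$A$, again by~\eqref{eq-y}. Moreover $A\ne w$, because $Y_w$ occurs in~$\kappa_t$ only if $t=t_w$, and then $\mu'$ contains no~$w$. By Lem.~\ref{lem-identities}(ii), we may replace every remaining tag by~$G$. Thus $\mu'+X+n'G\sim\mu'+(n'+1)G$, contrary to the induction hypothesis.
\end{proof}

Lemmas~\ref{lem-net}, \ref{lem-duplicator} and~\ref{lem-spoiler} show that, for every configuration $(q,v)$,
\begin{equation}\label{eq-reduction}
(q,v)\in\Reach\quad\text{iff}\quad q+v+X\not\sim q+v+G .
\end{equation}
Both BPPs are computable from the machine in polynomial time. Combining~\eqref{eq-reduction} with Thm.~\ref{thm-lossy}(i) and Thm.~\ref{thm-upper} gives the main result.

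\begin{theorem}\label{thm-main}
Branching bisimilarity is $\Fw$-complete on BPP, on normed BPP, and on totally normed BPP. Weak bisimilarity is $\Fw$-complete on totally normed BPP.
\end{theorem}

Every congruence on $\nn^V$ is definable in Presburger arithmetic~\cite{ES69}. In the absence of silent steps, a definition of bisimilarity can be computed from the BPP~\cite{Jan03}. The forward search computes only the part of~$\sim$ that it needs for its input, and this cannot be helped.

\begin{corollary}
No algorithm computes, from a totally normed BPP, a Presburger formula defining~$\simeq$. The same holds for~$\approx$.
\end{corollary}
\begin{proof}
By~\eqref{eq-reduction} we would obtain a Presburger formula for $\Reach$, and so decide whether $\Reach$ is finite. This contradicts Thm.~\ref{thm-lossy}(ii).
\end{proof}

\section{Conclusion}

Forward search with limited weakening is optimal for branching bisimilarity of BPP, at the level of the fast-growing classes. The difficulty of the problem does not come from unbounded silent behaviour. In the lower bound, a silent rule only renames a token, and no token can take two silent steps in a row. What makes the problem hard is that the visibility of such a step depends on the context.

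Several questions remain. When the number of variables is fixed, the search runs in primitive recursive time~\cite{FFSS11}, but we do not know the exact complexity for each number. We also do not know whether it is decidable if a given BPP is branching bisimilar to some finite-state process. Finally, our upper bound for weak bisimilarity covers only the totally normed case. The proof of Lem.~\ref{lem-limited} counts non-inert steps using~\eqref{eq-transfer}, and weak bisimilarity does not preserve this count.

\end{document}
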